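\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsfonts}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}

\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\U}{\mathbf{U}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\ee}{\mathfrak{e}}
\newcommand{\Ne}{\nabla_\eps}
\newcommand{\De}{\Delta_\eps}
\newcommand{\dxy}{\ud x \ud y}
\newcommand{\dxc}{\ud x \ud c}
\allowdisplaybreaks

\title{Validity of the Blasius Drag Law for Steady Navier--Stokes Flows without Backflow}
\author{Claude}
\date{Autonomous unpublished manuscript}

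\begin{document}
\maketitle

\begin{abstract}
We study steady, unforced Navier--Stokes flow past a finite flat plate, including its leading and trailing edges. Assuming only that the streamwise velocity is nonnegative, we prove that as the viscosity vanishes the skin friction converges to that of Blasius, the drag coefficient is asymptotic to $1.328\ldots\, Re^{-1/2}$, and the velocity converges in von Mises variables to the Blasius layer followed by Goldstein's wake. No closeness to an approximate solution is assumed. The same method derives the Prandtl equation under a general pressure gradient.
\end{abstract}

\section{Introduction and Notation}

A plate of length $L$ is held parallel to a uniform stream, on the center line of a channel with frictionless walls. Equivalently, it is one blade of a periodic cascade. We study steady flows that are symmetric about the center line, so the domain is $(x,Y) \in \Omega = \R \times (0,1)$ and the plate is $\Gamma = (0,L) \times \{0\}$. The velocity $\U = (U,V)$ solves
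\begin{align} \label{NS}
\U \cdot \nabla \U + \nabla P = \eps \Delta \U, \qquad \nabla \cdot \U = 0,
\end{align}
with the boundary conditions
\begin{align} \label{BC}
V|_{\p \Omega} = 0, \qquad U|_{\Gamma} = 0, \qquad U_Y|_{\p \Omega \setminus \overline{\Gamma}} = 0, \qquad \U - (1,0) \in H^1(\Omega).
\end{align}
A solution exists for all $\eps, L > 0$ (Appendix \ref{app}). The Reynolds number is $Re = L/\eps$, and the drag on one face of the plate is
\begin{align*}
D := \eps \int_0^L U_Y(x,0) \ud x.
\end{align*}

Computing $D$ for large $Re$ was the first application of boundary layer theory, by Prandtl \cite{Prandtl} and Blasius \cite{Blasius}. The existing justifications of the Blasius layer, beginning with those of Guo and Iyer \cite{GI1,GI2}, work downstream of the leading edge and prescribe inflow data that already agree with the expansion. Our aim is to show that the layer forms by itself from a uniform stream. Problem (\ref{NS})--(\ref{BC}) has no data that can be prepared. Moreover, it has no small parameter within distance $O(\eps)$ of the leading edge.

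Our only assumption is the absence of backflow:
\begin{align} \label{NB}
U \ge 0 \quad \text{in } \Omega.
\end{align}
Let $\Psi := \int_0^Y U$ be the stream function, and introduce the scaled quantities
\begin{align} \label{scaled}
y = \frac{Y}{\sqrt{\eps}}, \quad \psi = \frac{\Psi}{\sqrt{\eps}}, \quad (u,v) = (U,V), \quad \omega = \sqrt{\eps}(U_Y - V_x), \quad \tau = \omega|_{\Gamma}.
\end{align}
Solutions of (\ref{NS}) are real analytic in the interior \cite{Morrey}, so under (\ref{NB}) the function $\psi(x,\cdot)$ is strictly increasing. We may therefore regard $u, v, \omega$ as functions of the von Mises variables $(x,c)$, where $c = \psi(x,y)$. In these variables the Prandtl equation with outer speed $u_e(x)$ reads (see \cite{Oleinik})
\begin{align} \label{Pr}
\tfrac12 \p_x (u_*^2 - u_e^2) = \p_c ( u_*^2 \, \p_c u_* ) - u_* (\p_c u_*)^2.
\end{align}

The Blasius function is defined by
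\begin{align*}
2f''' + f f'' = 0, \qquad f(0) = f'(0) = 0, \qquad f'(\infty) = 1.
\end{align*}
It satisfies $f''(0) = 0.332\ldots$, $f'' > 0$, and $f''' < 0$ on $(0,\infty)$, and $f''$ decays like a Gaussian. For $0 < x \le L$ we set
\begin{align*}
\bar{u}(x,c) := f' \Big( f^{-1} \Big( \frac{c}{\sqrt{x}} \Big) \Big), \qquad \bar{\tau}(x) := \frac{f''(0)}{\sqrt{x}}.
\end{align*}
For $x \le 0$ we set $\bar{u} := 1$. For $x > L$ we let $\bar{u}$ be Goldstein's wake \cite{Goldstein}, that is, the solution of
\begin{align} \label{wake}
\bar{u}_x = (\bar{u} \bar{u}_c)_c, \qquad \bar{u} \bar{u}_c|_{c = 0} = 0,
\end{align}
which starts from the Blasius profile $\bar{u}(L,\cdot)$.

\begin{theorem}[Main Theorem] \label{thm.main}
Fix any $L > 0$. Consider any sequence of solutions to (\ref{NS})--(\ref{BC}) that satisfy (\ref{NB}), with $\eps \to 0$. Then the skin friction and the drag satisfy
\begin{align} \label{main.drag}
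\| \tau - \bar{\tau} \|_{L^1(0,L)} \to 0, \qquad \frac{2D}{L} = \frac{4 f''(0) + o(1)}{\sqrt{Re}}, \qquad 4f''(0) = 1.328\ldots
\end{align}
Moreover $\U \to (1,0)$ in $L^2_{loc}(\overline{\Omega})$, and in von Mises variables
\begin{align} \label{main.profile}
(u, v, \omega) \to (\bar{u}, 0, \bar{u} \bar{u}_c) \quad \text{in } L^p_{loc}(\R \times (0,\infty)) \text{ for } 1 \le p < 3.
\end{align}
\end{theorem}

Thus at high Reynolds number every solution of (\ref{NS})--(\ref{BC}) either has backflow or obeys the Blasius drag law.

The compactness part of the proof is local. It yields a second result, in which the pressure gradient and the length of the wall are arbitrary, and no condition is imposed at the inflow or outflow.

\begin{theorem} \label{thm.local}
Let $J$ be a bounded open interval and $\Omega_J := J \times (0,1)$. Let $\U_e \in C^1(\overline{\Omega_J})$ be a steady Euler flow with $U_e > 0$ and $\U_e(x,0) = (u_e(x), 0)$. Consider a sequence of solutions $\U \in C^\infty(\overline{\Omega_J})$ to (\ref{NS}), with $\eps \to 0$, such that
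\begin{align} \label{local.hyp}
\begin{aligned}
&\U|_{Y = 0} = 0, \qquad U \ge 0, \qquad U_Y - V_x \ge 0, \\
&\| \U - \U_e \|_{L^2(\Omega_J)}^2 + \eps \| \nabla \U \|_{L^2(\Omega_J)}^2 \lesssim \sqrt{\eps}.
\end{aligned}
\end{align}
Then along a subsequence $(u,v,\omega) \to (u_*, 0, u_* \p_c u_*)$ in $L^p_{loc}(J \times (0,\infty))$ for $p < 3$. The limit solves (\ref{Pr}) in distributions, with $u_*(x,0+) = 0$ and $u_*(x,\infty) = u_e(x)$ for a.e.\ $x$.
\end{theorem}

\begin{remark} \normalfont
Two things are not proved here. First, we do not show that (\ref{NS})--(\ref{BC}) has a solution satisfying (\ref{NB}). Computations for the plate in an unbounded stream find no backflow, either globally or near the edges \cite{DD,VD,JB}, but (\ref{NB}) remains a hypothesis. Second, (\ref{main.profile}) gives the velocity on each streamline. It does not bound the thickness of the sublayer $\psi = o(1)$, and we do not claim convergence of the profile in the variable $y$.
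\end{remark}

\subsection{Notation}

Let $\HH := H^2 \cap H^1_0(\Omega)$. For $\phi, \Theta \in \HH$, integration by parts gives
\begin{align} \label{null}
\int_\Omega \Delta \phi \, \Delta \Theta = \int_\Omega \nabla^2 \phi : \nabla^2 \Theta, \qquad \int_\Omega \phi_x \Delta \phi = 0.
\end{align}

\begin{definition} \label{def.sol} \normalfont
A solution of (\ref{NS})--(\ref{BC}) is a field $\U = (\Psi_Y, -\Psi_x)$ with $\phi := \Psi - Y \in \HH$ and $\phi_Y|_\Gamma = -1$, such that
\begin{align*}
\B(\Theta) := \int_\Omega \Delta \phi \, \big( \eps \Delta \Theta + \U \cdot \nabla \Theta \big)
\end{align*}
vanishes on $\HH_0 := \{ \Theta \in \HH : \Theta_Y|_\Gamma = 0 \}$.
\end{definition}

By Stokes regularity \cite{Galdi} and reflection, solutions are smooth on $\overline{\Omega}$ away from the two edges $(0,0)$ and $(L,0)$.

We write $\Ne = (\p_1, \p_2) := (\sqrt{\eps} \p_x, \p_y)$ and $\De := \Ne \cdot \Ne$. Since $v$ is not rescaled in (\ref{scaled}), we have $\Ne \psi = (-v, u)$ and $\omega = \De \psi$. Set
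\begin{align*}
s := \sqrt{u^2 + v^2}, \qquad \ee := |\Ne^2 \psi|^2 + \frac{s^4}{\psi^2}, \qquad \D := \frac{D}{\sqrt{\eps}} = \int_0^L \tau \ud x.
\end{align*}
The vorticity equation is
\begin{align} \label{vort}
T \omega = \De \omega, \qquad T := \eps^{-1/2} (u,v) \cdot \Ne,
\end{align}
and $T$ is skew-adjoint. For a function $G(x,c)$ we write $[G] := G(x, \psi(x,y))$. The symbols $G_x$, $G_c$ denote partial derivatives taken before this composition. We will constantly use
\begin{align*}
T[G] = u G_x, \qquad u \dxy = \dxc.
\end{align*}

The function $\zeta$ is a fixed smooth nonincreasing cutoff, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. The $L^2$ norm is denoted by $\| \cdot \|$. Constants in $\lesssim$ may depend on $L$, but not on $\eps$ or on the particular solution. Subsequences are not relabeled.

\subsection{Overview of Proof}

\subsubsection*{\normalfont \textit{Part 1: The Laminar Bound}}

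We test (\ref{vort}) against functions $[G]$. Convection then acts only on the explicit $x$-dependence of $G$, however large the solution is. When $G \sim \sqrt{c}$ near $c = 0$, the viscous term is coercive and controls $\int \tau^{3/2}$ (Lemma \ref{lem.wall}). The energy identity says that the total dissipation equals $\int \tau$. Since $\frac32 > 1$, the two facts together give $\D \lesssim 1$.

\subsubsection*{\normalfont \textit{Part 2: Compactness}}

This bound still allows the streamlines to oscillate on the scale $\sqrt{\eps}$, which would change the limit equation. We exclude such oscillations through the elliptic equation for the flow angle, which is single valued by (\ref{NB}). The sign of the vorticity, also a consequence of (\ref{NB}), handles the regions where the fluid is slow. We obtain a solution $u_*$ of (\ref{Pr}) on all of $\R \times (0,\infty)$, across both edges.

\subsubsection*{\normalfont \textit{Part 3: Identification}}

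Let $M(x) = \int_0^\infty (1 - u_*) \ud c$ be the momentum deficit of the limit. We apply Lemma \ref{lem.wall} again, taking for $G$ the height of the Blasius streamlines. Schematically, this gives
\begin{align*}
\text{drag} + \text{distance to Blasius} \le M(L).
\end{align*}
Following the wake to $x = \infty$ gives
\begin{align*}
M(L) \le \text{total dissipation} = \text{drag}.
\end{align*}
Hence the distance is zero. The flow near the edges never has to be resolved.

\subsection{Other Works}

Steady Prandtl expansions were justified over a moving wall by Guo and Nguyen \cite{GN}. Walls at rest were treated by Guo and Iyer \cite{GI1,GI2} on short intervals, and by G\'erard-Varet and Maekawa \cite{GVM} near forced shear flows. Gao and Zhang \cite{GZ1,GZ2} covered concave layers on long intervals and non-shear outer flows on short ones. Iyer and Masmoudi \cite{IM} proved global-in-$x$ stability of the Blasius layer. Recent extensions include \cite{GLMZ,MWWWW}. These works construct a solution near a given approximation and obtain uniform error bounds, which we do not. On the other hand, they do not describe other solutions, and they do not reach a sharp edge. The structure at the trailing edge is known formally from \cite{Stewartson,Messiter}.

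For flows that may be unsteady and have no sign condition, the drag coefficient of a plate is known to be bounded by a constant \cite{KG,VY}. We are not aware of an earlier derivation of the $Re^{-1/2}$ law for a finite plate. Sign conditions were used to obtain the unsteady $L^2$ inviscid limit in \cite{CKV}.

Several of our tools have antecedents. Testing against functions of the stream function is an integrated form of the Prandtl--Batchelor identity \cite{Batchelor,GXX2}. The algebra in Lemma \ref{lem.wall} is that of the thin film entropies of Dal Passo, Garcke and Gr\"un \cite{DGG}, and Lemma \ref{lem.hardy} consists of inequalities of Bernis type \cite{Bernis}. Sha, Wang and Xie \cite{SWX} have recently used a square root of the stream function to study rigidity of pipe flow. The equation for the flow angle was used for steady Euler flows by Hamel and Nadirashvili \cite{HN} and by Gui, Xie and Xu \cite{GXX1}. The angle is a nonlinear counterpart of the quotient $v/u_s$ of \cite{GN,GI1,GI2}. Likewise, the multipliers in Lemmas \ref{lem.wall} and \ref{lem.outer} are nonlinear counterparts of the weighted stream function quotient of \cite{GZ1,IM}.

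\section{Uniform Estimates} \label{sec.est}

In this section $\U$ solves (\ref{NS})--(\ref{BC}) and satisfies (\ref{NB}), and $\eps$ is small depending only on $L$. Note that $\tau \ge 0$. Fix a smooth $\phi_0 \in \HH$ of bounded support with $\p_Y \phi_0|_\Gamma = -1$, so that $\phi - \phi_0 \in \HH_0$.

\subsection{Energy and Sign of the Vorticity}

\begin{lemma} \label{lem.sign}
We have $\tau \in L^1(0,L)$. If $\Theta \in \HH$ is Lipschitz near the edges, then
\begin{align} \label{green}
\B(\Theta) = - \eps \int_\Gamma U_Y \Theta_Y \ud x.
\end{align}
Moreover,
\begin{align} \label{energy}
\D = \iint \omega^2 \dxy = \iint |\Ne^2 \psi|^2 \dxy,
\end{align}
and $\omega \ge 0$, $\phi \le 0$, $U(x,0) \le 1$.
\end{lemma}

\begin{proof}
If $\Theta$ vanishes near the edges, (\ref{green}) is Green's formula, because $\Delta \phi = 0$ on $\p \Omega \setminus \overline{\Gamma}$. In general, let $r$ be the distance to the edges and let $\zeta_k := \zeta( (\log r)_- / \log k )$, where $(\cdot)_-$ is the negative part. The function $|\nabla \zeta_k| + r |\nabla^2 \zeta_k|$ is $O(1/(r \log k))$ and supported in $k^{-2} \le r \le k^{-1}$, so it tends to $0$ in $L^2$. Since $|\Theta| \lesssim r$ near the edges, $\zeta_k \Theta \to \Theta$ in $\HH$. Taking $\Theta = \phi_0$ and using Fatou's lemma shows $\tau \in L^1$. Then (\ref{green}) follows by dominated convergence.

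Next, $\B(\phi) = \B(\phi_0) = D$. As $\U \cdot \nabla \phi = \phi_x$, this and (\ref{null}) give (\ref{energy}).

Finally, for $0 \le g \in C_c^\infty(\Omega)$, solve $\eps \Delta \Theta + \U \cdot \nabla \Theta = -g$ in $H^1_0(\Omega)$ by the Lax--Milgram theorem. Testing against $\Theta_-$ gives $\Theta \ge 0$. Since $\U - (1,0) \in L^p$ for $2 \le p < \infty$, elliptic regularity gives $\Theta \in \HH \cap W^{2,3}$. Thus $\Theta$ is Lipschitz and $\Theta_Y|_\Gamma \ge 0$, and (\ref{green}) yields $\int g \Delta \phi \ge 0$. Hence $\Delta \phi \ge 0$. It follows that $\phi \le 0$ and $U(x,0) \le 1$.
\end{proof}

Let $G$ be smooth and compactly supported in $\R \times [0, \eps^{-1/2})$, with $G(x,0) = 0$. Then $[G] \in \HH_0$, since $u = 0$ on $\Gamma$. This gives our basic identity:
\begin{align} \label{tube}
\iint \omega \, \De [G] \dxy = - \iint \omega \, G_x \dxc.
\end{align}

\subsection{Hardy Inequalities}

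\begin{lemma} \label{lem.hardy}
For $a > 0$ and $\chi \in C_c^\infty(\R)$, the following hold for a.e.\ $x$ in (\ref{h1})--(\ref{h2}) and for every $y > 0$ in (\ref{h3}):
\begin{align}
\label{h1} &\int \frac{u^4}{(\psi + a)^2} \ud y \le \frac{2 u(x,0)^3}{a} + 9 \int u_y^2 \ud y, \\
\label{h2} &\int \frac{u^2 v^2}{\psi^2} \ud y \lesssim \int \Big( |\Ne^2 \psi|^2 + \frac{v^4}{\psi^2} \Big) \ud y, \\
\label{h3} &\int \chi^4 \frac{v^4}{\psi^2} \ud x \lesssim \int \Big( \chi^4 |\Ne^2 \psi|^2 + \eps^2 |\chi'|^4 \psi^2 \Big) \ud x.
\end{align}
\end{lemma}

\begin{proof}
Write $u (\psi + a)^{-2} = - \p_y (\psi + a)^{-1}$ and integrate by parts. The term at the upper endpoint is nonpositive because $u \ge 0$, and $v(x,0) = 0$. Hence
\begin{align*}
\int \frac{u^4}{(\psi + a)^2} \le \frac{u(x,0)^3}{a} + 3 \int \frac{u^2 u_y}{\psi + a}, \qquad \int \frac{u^2 v^2}{(\psi + a)^2} \le \int \frac{v^2 u_y + 2 u v v_y}{\psi + a}.
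\end{align*}
Young's inequality gives (\ref{h1}), and also (\ref{h2}) upon letting $a \to 0$. Similarly $v \psi^{-2} = \p_1 \psi^{-1}$, so
\begin{align*}
\int \chi^4 \frac{v^4}{\psi^2} \ud x = - \int \frac{3 \chi^4 v^2 \p_1 v + 4 \sqrt{\eps} \chi^3 \chi' v^3}{\psi} \ud x.
\end{align*}
Young's inequality gives (\ref{h3}).
\end{proof}

Since $\psi$ is bounded, we may let $\chi \to 1$ in (\ref{h3}). On the plate we may let $a \to 0$ in (\ref{h1}). Using (\ref{energy}), we obtain for every interval $I$
\begin{align} \label{hardy}
\iint_{0 < x < L} \ee \dxy + \iint \frac{v^2 s^2}{\psi^2} \dxy \lesssim \D, \qquad \iint_{x \in I} \frac{s^4}{(1 + \psi)^2} \dxy \lesssim \D + |I|.
\end{align}

\subsection{Coercivity at the Wall}

Let $b(x,c)$ be either the Couette profile $\sqrt{2c}$ or the Blasius profile $\bar{u}$. In both cases $(b b_c)_c \le 0$. Also $b$ is a smooth function of $(x, \sqrt{c})$, with $b = \sqrt{2 \beta c} \, (1 + O(\sqrt{c}))$ as $c \to 0$. Here $\beta = 1$ in the first case and $\beta = \bar{\tau}$ in the second.

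Let $I \Subset (0,L)$ have length $\ell$, let $\chi \in C_c^\infty(I)$ with $0 \le \chi \le 1$, and let $0 < 2K < \eps^{-1/2}$. In the Couette case we assume $|\chi^{(i)}| \lesssim \ell^{-i}$ for $i \le 2$, and in the Blasius case we assume $K \ge 1$. Define
\begin{align} \label{Gdef}
G(x,c) := \chi(x) \, \zeta \Big( \frac{c}{K} \Big) \int_0^c \frac{\ud c'}{b(x,c')}.
\end{align}

\begin{lemma} \label{lem.wall}
The following estimate holds:
\begin{align} \label{wall}
\begin{aligned}
&\int \chi \Big\{ \frac{2 \tau^{3/2}}{3 \sqrt{\beta}} + \frac13 \int_0^K |(b b_c)_c| \frac{u^3}{b^3} \ud c \Big\} \ud x \\
&\qquad \le - \iint \omega G_x \dxc + C \iint_{K < \psi < 2K} \frac{\chi \, \ee}{b} \dxy + C' \mathcal{R},
\end{aligned}
\end{align}
where $\mathcal{R} := (\sqrt{\eps} \D / \ell)^{3/4} + \eps^{3/4} \ell^{-3/2} (K \D)^{1/2}$. In the Couette case, $C$ and $C'$ are independent of $I$, $\chi$ and $K$. In the Blasius case, $C$ depends on $I$, and $C'$ depends on $I$, $\chi$ and $K$.
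\end{lemma}

\begin{proof}
\textit{Step 1: Completing the square.} Replace $b(x,c)$ by $b(x, c + a)$ with $a > 0$ small, so that $G$ is smooth and (\ref{tube}) applies. For symmetric $2 \times 2$ matrices define the positive definite form
\begin{align*}
Q(A,A') := \tfrac13 \operatorname{tr} A \operatorname{tr} A' + \tfrac23 A : A', \qquad Q(A) := Q(A,A).
\end{align*}
By (\ref{null}), $\iint \omega \De [G] = \iint Q(\Ne^2 \psi, \Ne^2 [G])$. With $N := \Ne \psi \otimes \Ne \psi$ we have
\begin{align*}
&\Ne^2 [G] = G_c \Ne^2 \psi + G_{cc} N + O \big( \sqrt{\eps} |G_{xc}| s + \eps |G_{xx}| \big), \\
&Q(N) = s^4, \qquad Q(\Ne^2 \psi, N) = \tfrac13 \Ne \cdot (s^2 \Ne \psi).
\end{align*}
Since $\Ne \psi = 0$ on the plate, every smooth $g(x,c)$ supported in $\operatorname{supp} \chi \times [0,2K]$ satisfies
\begin{align*}
\iint g \, Q(\Ne^2 \psi, N) \dxy = - \frac13 \iint g_c s^4 \dxy + O \Big( \sqrt{\eps} \iint |g_x| s^3 \dxy \Big).
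\end{align*}
Put $\kappa := \chi \zeta(c/K) / b$ and $\lambda := b_c / b$, and take $g = G_{cc} + 2 \kappa \lambda$. We obtain
\begin{align} \label{square}
\begin{aligned}
\iint \omega \De [G] \dxy = \iint \Big\{ & \kappa \, Q(\Ne^2 \psi - \lambda N) + (G_c - \kappa) Q(\Ne^2 \psi) \\
& - \Big( \tfrac13 G_{ccc} + \tfrac23 (\kappa \lambda)_c + \kappa \lambda^2 \Big) s^4 \Big\} \dxy + \text{Error}.
\end{aligned}
\end{align}

For $c < K$ we have $G_c = \kappa$ and $\kappa \lambda = - \kappa_c$. The coefficient of $s^4$ there is
\begin{align*}
\tfrac13 \kappa_{cc} - \kappa \lambda^2 = - \frac{\chi (b b_c)_c}{3 b^3} \ge 0.
\end{align*}
As $s^4 \dxy \ge u^3 \dxc$, this produces the second term on the left of (\ref{wall}). For $K < c < 2K$, the last two terms in the braces are $O(\chi \ee / b)$.

Uniformly in $a$, we have $|\p_x^i \p_c^j G| \lesssim \ell^{-i} c^{1/2 - j}$ for $i, j \le 2$, and $|(\kappa \lambda)_x| \lesssim \ell^{-1} c^{-3/2}$. Hence
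\begin{align*}
|\text{Error}| \lesssim \iint_{x \in I} \Big( \frac{\sqrt{\eps}}{\ell} \, \ee^{3/4} + \frac{\eps \sqrt{K}}{\ell^2} \, \ee^{1/2} \Big) \dxy \lesssim \mathcal{R}.
\end{align*}
Here we used (\ref{hardy}) and H\"older's inequality on a region of area $\ell / \sqrt{\eps}$.

\textit{Step 2: $a \downarrow 0$ at fixed $\eps$.} Fix $x \in I$ with $\tau(x) > 0$, and set $y = t \sqrt{2a / \tau}$. For fixed $t$, Taylor expansion at the wall gives $(\psi + a)/a \to 1 + t^2$ and
\begin{align*}
\Ne^2 \psi - \lambda N \to \frac{\tau}{1 + t^2} \, e_2 \otimes e_2, \qquad \kappa \frac{\ud y}{\ud t} \to \frac{\chi}{\sqrt{\beta \tau (1 + t^2)}}.
\end{align*}
By Fatou's lemma,
\begin{align*}
\liminf_{a \to 0} \int \kappa \, Q(\Ne^2 \psi - \lambda N) \ud y \ge \chi \frac{\tau^{3/2}}{\sqrt{\beta}} \int_0^\infty \frac{\ud t}{(1 + t^2)^{5/2}} = \chi \frac{2 \tau^{3/2}}{3 \sqrt{\beta}}.
\end{align*}
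This bound is trivial where $\tau = 0$. Insert (\ref{square}) into (\ref{tube}). Fatou's lemma for the nonnegative terms and dominated convergence for $\iint \omega G_x$ give (\ref{wall}).
\end{proof}

\subsection{The Laminar Bound}

\begin{proposition} \label{prop.drag}
We have $\D \lesssim 1$. Moreover, for $0 < \eta \le L/2$,
\begin{align} \label{edge}
\int_0^\eta \tau \ud x + \int_{L - \eta}^L \tau \ud x \lesssim \eta^{1/6} + \eps^{1/12}.
\end{align}
\end{proposition}

\begin{proof}
\textit{Step 1: Away from the edges.} Apply Lemma \ref{lem.wall} in the Couette case, with $\ell \gtrsim \eps^{3/4}$ and $K = \sqrt{\ell}$. On the set $\{ x \in I, \ \psi < 2K \}$ we have $\iint u \dxy = 2 \ell K$ and, by (\ref{hardy}), $\iint u^4 \dxy \lesssim K^2 \D$. Interpolating between these,
\begin{align*}
\ell^{1/4} \Big| \iint \omega G_x \dxc \Big| \lesssim \frac{K}{\ell} \| \omega \| \, (\ell K)^{1/3} (K^2 \D)^{1/6} = \ell^{1/6} \D^{2/3}.
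\end{align*}
With $\varrho := \eps^{3/2} \ell^{-2} \lesssim 1$ we also have $\ell^{1/4} \mathcal{R} = \varrho^{1/4} \D^{3/4} + \varrho^{1/2} \D^{1/2}$. Therefore $\ell^{1/4} \int \chi \tau^{3/2} \lesssim 1 + \D$, and H\"older's inequality gives
\begin{align} \label{whitney}
\int \chi \tau \ud x \lesssim \ell^{1/6} (1 + \D)^{2/3}.
\end{align}

\textit{Step 2: Near the edges.} Let $\ell = \eps^{3/4}$ and $d = \eps^{13/12}$, and let $\chi = \zeta(|x - x_e| / \ell)$ with $x_e \in \{0, L\}$. We use (\ref{green}) with the Hopf-type function $\Theta = \chi(x) Y \zeta(Y/d)$. Since $V(x,0) = 0$ and $0 \le U(x,0) \le 1$, Poincar\'e's inequality gives
\begin{align*}
\| \U \cdot \nabla \Theta \|_{L^2(\Omega)} \lesssim d \| \nabla \U \|_{L^2(\Omega)} + d^{3/2} \ell^{-1/2}, \qquad \| \Delta \Theta \|_{L^2(\Omega)} \lesssim (\ell / d)^{1/2}.
\end{align*}
By (\ref{energy}), $\| \Delta \phi \|_{L^2(\Omega)}^2 = \| \nabla \U \|_{L^2(\Omega)}^2 = \D / \sqrt{\eps}$. Hence
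\begin{align} \label{hopf}
\int_0^L \chi \tau \ud x = - \frac{\B(\Theta)}{\sqrt{\eps}} \lesssim \Big( \frac{\sqrt{\eps} \, \ell \D}{d} \Big)^{1/2} + \frac{d}{\eps} \D \lesssim \eps^{1/12} (1 + \D).
\end{align}

\textit{Step 3: Summation.} Cover the rest of the plate by the middle thirds of intervals whose lengths are dyadic and comparable to their distance from the edges. A bounded number of intervals of each length suffices. Summing (\ref{whitney}) and (\ref{hopf}) bounds the left side of (\ref{edge}) by a multiple of
\begin{align*}
\eta^{1/6} (1 + \D)^{2/3} + \eps^{1/12} (1 + \D).
\end{align*}
The choice $\eta = L/2$ gives $\D \lesssim 1$, and (\ref{edge}) follows.
\end{proof}

\subsection{The Outer Flow}

\begin{lemma} \label{lem.outer}
Let $F(x) := \int_0^1 ( \frac12 U |\nabla \phi|^2 + \phi_x^2 ) \ud Y$. For every $x_0 \in \R$,
\begin{align} \label{outer}
\int_{x_0}^{x_0 + 1} F \ud x \lesssim \sqrt{\eps} \, \min \{ 1, e^{x_0/8} \}.
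\end{align}
\end{lemma}

\begin{proof}
Since $\int_0^1 U \ud Y = 1$ and $U \ge 0$,
\begin{align} \label{poinc}
\sup_Y |\phi| \le \int_0^1 (1 - U)_+ \ud Y = \int_0^1 (U - 1)_+ \ud Y \le \sqrt{2F}.
\end{align}
In particular $| \int_0^1 U \phi \phi_x \ud Y | \le 2F$.

Let $\rho := e^{-|x - x_0|/8}$ and $\chi := \int_x^\infty \rho$, so that $\chi \ge 8 \rho$. By (\ref{green}),
\begin{align*}
\B(\chi \phi) = \B(\chi \phi_0) \le \chi(0) D \lesssim \sqrt{\eps} \min \{ 1, e^{x_0/8} \}.
\end{align*}
We now bound $\B(\chi \phi)$ from below. We have $\U \cdot \nabla (\chi \phi) = \chi \phi_x - \rho U \phi$ and $U = 1 + \phi_Y$. Integrating by parts,
\begin{align*}
\int_\Omega \chi \phi_x \Delta \phi &= \frac12 \int_\Omega \rho (\phi_x^2 - \phi_Y^2), \\
- \int_\Omega \rho U \phi \Delta \phi &= \frac12 \int_\Omega \rho (U + 1) |\nabla \phi|^2 + \int_\Omega \rho' U \phi \phi_x.
\end{align*}
The sum of these is $\int \rho F + \int_\Omega \rho' U \phi \phi_x \ge \frac34 \int \rho F$. By (\ref{poinc}) and Young's inequality, the viscous term satisfies
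\begin{align*}
\eps \int_\Omega \Delta \phi \, ( \chi \Delta \phi - 2 \rho \phi_x - \rho' \phi ) \ge - C \eps \int \rho F.
\end{align*}
Thus $\B(\chi \phi) \ge \frac12 \int \rho F$ for small $\eps$, which proves (\ref{outer}).
\end{proof}

\section{Compactness in von Mises Variables} \label{sec.comp}

This section makes no use of the plate. Let $J$ be an open interval, and let $u_e > 0$ be continuous on $J$. We consider a sequence of smooth solutions to (\ref{vort}) on $J \times (0, \eps^{-1/2})$, with $\eps \to 0$ and $\omega \ge 0$. We assume that $\psi(x, \cdot)$ increases strictly from $0$ to a value that tends to infinity, locally uniformly in $x$. We also assume, for every $I \Subset J$ and every $K > 0$, that
\begin{align}
\label{H1} &\iint_{x \in I} \Big( |\Ne^2 \psi|^2 + \frac{s^4}{(1 + \psi)^2} + \frac{v^2 s^2}{\psi^2} \Big) \dxy \le C_I, \\
\label{H2} &\limsup_{\eps \to 0} \iint_{x \in I, \, \psi < K} \Big( u \min \{ |s - u_e|^2, 1 \} + v^2 \Big) \dxy \le C_I.
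\end{align}

\begin{proposition} \label{prop.comp}
Along a subsequence, $(u,v,\omega) \to (u_*, 0, \omega_*)$ in $L^p_{loc}(J \times (0,\infty))$ for $p < 3$. For a.e.\ $x$, the function $u_*(x,\cdot)$ is nonnegative, nondecreasing and absolutely continuous, and it tends to $u_e(x)$ at infinity. The function $\omega_* = u_* \p_c u_*$ is locally bounded, $u_*$ solves (\ref{Pr}), and
\begin{align} \label{lsc}
\iint u_* (\p_c u_*)^2 \dxc \le \liminf_{\eps \to 0} \iint \omega^2 \dxy.
\end{align}
\end{proposition}

By a \textit{tube} we mean a set $\{ (x,y) : (x, \psi) \in R \}$, where $R$ is a fixed compact rectangle in $J \times (0,\infty)$. Constants may depend on $R$. A tube has area $O(\eps^{-1/2})$, and we have no better bound. However, $\iint u \dxy = |R|$, so (\ref{H1}) and (\ref{H2}) imply that on every tube
\begin{align} \label{tube.bounds}
\iint \big( u + s^2 + s^4 + \omega^2 \big) \dxy \lesssim 1.
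\end{align}
In particular, the part of a tube where $s > \delta$ has area $O(\delta^{-2})$.

\subsection{Vorticity Estimates}

\begin{lemma} \label{lem.vort}
On every tube, $\sup \omega + \iint |\Ne \omega|^2 \dxy \lesssim 1$.
\end{lemma}

\begin{proof}
The function $g = \sqrt{1 + \omega}$ satisfies $Tg - \De g = |\Ne g|^2 / g$. Test this against $[\xi]^2$, where $\xi(x,c)$ is a cutoff. By (\ref{tube.bounds}),
\begin{align} \label{renorm}
\iint \xi^2 \frac{|\Ne \omega|^2}{(1 + \omega)^{3/2}} \dxy \lesssim \iint_{\operatorname{supp} [\xi]} \sqrt{1 + \omega} \, (u + s^2 + \eps) \dxy \lesssim 1.
\end{align}
It therefore suffices to bound $\omega$.

For $k \ge 1$ let $Z := \zeta(\omega / k)$. By (\ref{renorm}), the integral of $k^{-2} |\Ne \omega|^2$ over the part of a tube where $\omega \le 2k$ is $O(k^{-1/2})$. The part where $\omega > k$ has area $O(k^{-2})$. Hence, on every tube,
\begin{align} \label{Zsmall}
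\iint \Big( |TZ - \De Z| + (1 + s) |\Ne Z| + s (1 - Z) \Big) \dxy \lesssim k^{-1/4}.
\end{align}

Take rectangles $R \Subset R' \Subset R''$, with $x$-ranges $I \Subset I' \Subset I''$. Suppose that $\omega > 2k$ at some point of $R$. By the maximum principle for (\ref{vort}), there is an arc $\mathcal{C} \subset R'$ from that point to $\p R'$ on which $\omega > 2k$. Its projection to at least one of the two axes contains an interval of length $d = d(R, R') > 0$.

Suppose first that this holds for the $x$-axis. Let $\xi$ be a cutoff with $\xi = 1$ on $R'$. On each vertical line that meets $\mathcal{C}$, the function $[\xi] (1 - Z)$ takes both values $0$ and $1$. Thus
\begin{align*}
d \le \iint \big| \p_y \big( [\xi] (1 - Z) \big) \big| \dxy \lesssim k^{-1/4}.
\end{align*}

Otherwise $\mathcal{C}$ crosses a strip $\Sigma = I'' \times (c_1, c_1 + d)$. It then separates the part of $\Sigma$ to the left of $R'$ from the part to the right. Let $\Lambda := Z$ on the component of $\Sigma \setminus \mathcal{C}$ that contains the left part, and let $\Lambda := 0$ on the rest of $\Sigma$. Since $Z$ vanishes near $\mathcal{C}$, the function $\Lambda$ is smooth in $(x,y)$, and near each point it coincides with either $Z$ or $0$.

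Choose $\chi \in C_c^\infty(I'')$ with $\chi = 1$ on $I'$. Let $\xi \in C_c^\infty(c_1, c_1 + d)$ be a translate of a fixed function with integral $1$. Then
\begin{align*}
\iint \Lambda \chi' \xi \dxc = \iint \Big( \Ne \Lambda \cdot \Ne [\chi \xi] - (T \Lambda - \De \Lambda) \chi \xi \Big) \dxy.
\end{align*}
On the support of $\chi'$, we have $\Lambda = Z$ to the left of $R'$ and $\Lambda = 0$ to the right. By (\ref{Zsmall}), the left side is therefore $1 + O(k^{-1/4})$, while the right side is $O(k^{-1/4})$.

In both cases $k \lesssim 1$.
\end{proof}

\begin{lemma} \label{lem.avg}
Along a subsequence there is $\omega_* \in L^\infty_{loc}$ such that, for a.e.\ $x$, $\omega(x, \cdot) \to \omega_*(x, \cdot)$ weakly-$*$ in $L^\infty_{loc}(0,\infty)$.
\end{lemma}

\begin{proof}
Let $\omega_*$ be a weak-$*$ limit in $(x,c)$. For $\xi \in C_c^\infty(0,\infty)$, equation (\ref{vort}) gives
\begin{align*}
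\frac{\ud}{\ud x} \Big( \int \omega \xi \ud c - \sqrt{\eps} \int \xi \, \p_1 \omega \ud y \Big) = - \int \xi' \, \Ne \psi \cdot \Ne \omega \ud y.
\end{align*}
By Lemma \ref{lem.vort}, the right side is bounded in $L^1_{loc}(J)$, and the second term in the parentheses is $O(\eps^{1/4})$ in $L^1_{loc}(J)$. So $\int \omega \xi \ud c$ is compact in $L^1_{loc}(J)$. We conclude by taking a countable dense family of functions $\xi$.
\end{proof}

\subsection{The Flow Angle}

Where $s > 0$, write $(u,v) = s (\cos \theta, \sin \theta)$ with $|\theta| \le \pi/2$.

\begin{lemma} \label{lem.angle}
On every tube, and for every $\delta > 0$, $\iint_{s > \delta} s^2 |\Ne \theta|^2 \dxy \to 0$.
\end{lemma}

\begin{proof}
We have $s^2 \Ne \theta = u \Ne v - v \Ne u$ and $\De (u,v) = (\p_2 \omega, - \p_1 \omega)$. Hence (\ref{vort}) can be written as
\begin{align*}
\Ne \cdot (s^2 \Ne \theta) = - \sqrt{\eps} \, \De \omega.
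\end{align*}
Fix $\eta > 0$. Let $\xi = \chi(x) g(\psi) h(s)$, where all three factors are smooth with values in $[0,1]$. We take $\chi g$ compactly supported in $J \times (0,\infty)$ and equal to $1$ on the tube. We take $h = 0$ near $0$ and $h = 1$ on $[\delta, \infty)$. Using logarithmic cutoffs, we can arrange that $|g'(c)| \le \eta / c$ and $|h'(s)| \le \eta / s$.

Test the equation against $\theta \xi^2$, and use $s |\theta| \le \frac{\pi}{2} |v|$. This gives
\begin{align*}
\iint \xi^2 s^2 |\Ne \theta|^2 \dxy \lesssim \iint v^2 |\Ne \xi|^2 \dxy + \sqrt{\eps} \iint |\Ne \omega| \, |\Ne (\theta \xi^2)| \dxy,
\end{align*}
with an absolute constant. The support of $\xi$ lies in a tube, and $s$ is bounded below on it. So $|\Ne (\theta \xi^2)| \le C_\eta (s + |\Ne^2 \psi|)$, and the last term is at most $C_\eta \sqrt{\eps}$ by Lemma \ref{lem.vort}. The first term on the right is bounded by
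\begin{align*}
C_\eta \eps + C \eta^2 \iint \chi^2 \Big( \frac{v^2 s^2}{\psi^2} + |\Ne^2 \psi|^2 \Big) \dxy.
\end{align*}
Using (\ref{H1}), we let $\eps \to 0$ and then $\eta \to 0$.
\end{proof}

\subsection{Strong Convergence}

Define $u_* \ge 0$ by
\begin{align*}
\tfrac12 u_*^2(x,c) := \Big( \tfrac12 u_e^2(x) - \int_c^\infty \omega_*(x,c') \ud c' \Big)_+.
\end{align*}
This function is nondecreasing and absolutely continuous in $c$, and $\p_c u_* = \omega_* / u_*$ where $u_* > 0$.

\begin{lemma} \label{lem.speed}
We have $s \to u_*$ in $L^p_{loc}(J \times (0,\infty))$ for $p < 3$. Moreover $u_*(x,\infty) = u_e(x)$ for a.e.\ $x$.
\end{lemma}

\begin{proof}
The function $z := s^2/2$ satisfies $z_y = u \omega + s^2 \p_1 \theta$ where $s > 0$. Fix $c < c'$ and $\delta > 0$. Let $e(x)$ be the integral of $s^2 |\p_1 \theta|$ over $\{ y : c < \psi < c', \ s > \delta \}$. We claim that
\begin{align} \label{skor}
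\Big| z(x,c) - \Big( z(x,c') - \int_c^{c'} \omega \Big)_+ \Big| \le \delta^2 + e(x).
\end{align}
If $s > \delta$ on all of $[c,c']$, this follows by integration. Otherwise, integrate from $c$ to the first point where $s \le \delta$, and from the last such point to $c'$. Since $\omega \ge 0$, both terms on the left of (\ref{skor}) then lie in $[0, \delta^2 + e(x)]$. This proves the claim.

By Lemma \ref{lem.angle} and (\ref{tube.bounds}), $e \to 0$ in $L^1_{loc}(J)$. Since $\delta$ is arbitrary, Lemma \ref{lem.avg} shows that
\begin{align*}
\int_I \min \Big\{ \Big| z(x,c) - \Big( z(x,c') - \int_c^{c'} \omega_* \Big)_+ \Big|, 1 \Big\} \ud x \to 0.
\end{align*}
Average this over $c' \in (K, 2K)$. By (\ref{H2}), replacing $z(x,c')$ by $u_e^2/2$ costs $O(K^{-1/2})$ in the limit. Letting $K \to \infty$ shows that $s \to u_*$ locally in measure.

Since $s^3 \dxc \le s^4 \dxy$, the sequence is bounded in $L^3_{loc}$, and the $L^p$ convergence follows. The last assertion follows from (\ref{H2}), Fatou's lemma and the monotonicity of $u_*$.
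\end{proof}

\begin{lemma} \label{lem.circ}
On every tube, and for every $\delta > 0$,
\begin{align} \label{circ}
\iint v^2 \dxy \to 0, \qquad \limsup_{\eps \to 0} \iint_{s < \delta} \omega \dxy \lesssim \delta.
\end{align}
\end{lemma}

\begin{proof}
We have
\begin{align} \label{split}
s^2 \dxy = s \dxc + s (s - u) \dxy, \qquad \tfrac12 v^2 \le s (s - u) \le v^2.
\end{align}
Push the measure $s(s-u) \dxy$ forward to $J \times (0,\infty)$, and let $\mu$ be the weak limit along any convergent subsequence. By (\ref{H2}), $\mu (I \times (0,\infty)) < \infty$ for $I \Subset J$.

Let $0 \le \xi \in C_c^\infty(J \times (0,\infty))$. Since $\omega = \De \psi$,
\begin{align*}
\iint \omega \xi \dxy = \iint ( - s^2 \xi_c + \sqrt{\eps} \, v \xi_x ) \dxy \to \iint \xi \, \p_c u_* \dxc - \int \xi_c \ud \mu.
\end{align*}
Let $h_\delta := 1 - \zeta(\cdot / \delta)$. As $u \le s$, Lemmas \ref{lem.avg} and \ref{lem.speed} give
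\begin{align*}
\iint \omega h_\delta(s) \xi \dxy \ge \iint \omega \frac{h_\delta(s)}{s} \xi \dxc \to \iint h_\delta(u_*) \, \xi \, \p_c u_* \dxc.
\end{align*}
Subtract these two relations, and note that $\int \zeta(u_* / \delta) \, \p_c u_* \ud c \le 2 \delta$. We find
\begin{align} \label{circ2}
0 \le \limsup_{\eps \to 0} \iint \omega \, \zeta(s/\delta) \, \xi \dxy \le C_\xi \delta - \int \xi_c \ud \mu.
\end{align}
Letting $\delta \to 0$ shows that $\p_c \mu \ge 0$. A nonnegative measure that is nondecreasing in $c$ and has finite mass must vanish. So $\mu = 0$, and (\ref{circ}) follows from (\ref{split}) and (\ref{circ2}).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.comp}]
On a tube, $\iint |v| \dxc \le \| v \| \| u \| \to 0$. Together with Lemma \ref{lem.speed}, this gives the convergence of $(u,v)$. By (\ref{circ}),
\begin{align} \label{slow}
\limsup_{\eps \to 0} \iint \omega \, \zeta(s/\delta) \dxc \lesssim \delta^2.
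\end{align}
Hence $\omega_* = 0$ a.e.\ on $\{ u_* = 0 \}$, and so $\omega_* = u_* \p_c u_*$.

By Lemma \ref{lem.vort} and (\ref{tube.bounds}), $\iint | \p_y (\omega h_\delta(s)) | \dxy \le C_\delta$ on a tube. Thus $\omega h_\delta(s)$ differs from its mollification in $c$ at scale $t$ by at most $C_\delta t$ in $L^1_{loc}(\dxc)$. For fixed $t$, these mollifications converge in $L^1_{loc}$ by Lemmas \ref{lem.avg} and \ref{lem.speed}. So $\omega h_\delta(s)$ converges strongly. By (\ref{slow}) and Lemma \ref{lem.vort}, $\omega \to \omega_*$ in $L^p_{loc}$ for all $p < \infty$.

For $\xi \in C_c^\infty(J \times (0,\infty))$ we now claim that
\begin{align} \label{quad}
\begin{aligned}
\iint \omega s^2 \xi \dxy &\to \iint u_* \omega_* \xi \dxc, \\
\iint \omega^2 \xi \dxy &\to \iint u_* (\p_c u_*)^2 \xi \dxc.
\end{aligned}
\end{align}
The first limit follows from (\ref{split}) and (\ref{circ}). In the second, inserting the factor $h_\delta(s)$ costs $O(\delta)$, by (\ref{circ}) and the bound on $\omega$. Once this factor is present, (\ref{split}) allows us to replace $\dxy$ by $s^{-1} \dxc$. We then let $\eps \to 0$ and $\delta \to 0$. This proves (\ref{quad}), and with it (\ref{lsc}).

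Finally, let $G = \zeta(c/K) \int_0^c \xi$ with $K$ large. This function is compactly supported in $J \times (0,\infty)$, so (\ref{tube}) follows from (\ref{vort}). We have
\begin{align} \label{lapG}
\De [G] = G_c \omega + G_{cc} s^2 + O( \sqrt{\eps} s + \eps ).
\end{align}
By (\ref{H1}), the region $K < \psi < 2K$ contributes $O(1/K) + o(1)$ to the left side of (\ref{tube}). Letting $\eps \to 0$ and then $K \to \infty$, we obtain
\begin{align*}
\iint \Big( u_* (\p_c u_*)^2 \xi + u_* \omega_* \xi_c + \tfrac12 (u_e^2 - u_*^2) \xi_x \Big) \dxc = 0,
\end{align*}
which is (\ref{Pr}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.local}]
Let $\Psi_e := \int_0^Y U_e$. By (\ref{local.hyp}) and interpolation, $\Psi - \Psi_e \to 0$ in $H^{5/4}(\Omega_J)$, and hence uniformly. So $\psi(x, \eps^{-1/2})$ is comparable to $\eps^{-1/2}$. The proof of Lemma \ref{lem.hardy} applies unchanged with $\chi \in C_c^\infty(J)$. It gives (\ref{H1}), as well as $\iint u^4 \psi^{-2} \dxy \lesssim 1$.

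Let $g(x) := \int_0^1 |\U - \U_e|^2 \ud Y$, and let $Y = H(x) \le 1$ be the streamline $\psi = K$. Then $H \min U_e \le K \sqrt{\eps} + \sqrt{H g}$, which gives $H^3 \lesssim K^3 \eps^{3/2} + g$. Therefore
\begin{align*}
\iint_{\psi < K} |(u,v) - (u_e, 0)|^2 \dxy \lesssim \frac{1}{\sqrt{\eps}} \int_J (g + H^3) \ud x \lesssim 1 + K^3 \eps.
\end{align*}
Since $u \min \{ |s - u_e|^2, 1 \} \lesssim |s - u_e|^2$, this implies (\ref{H2}). Proposition \ref{prop.comp} therefore applies. Fatou's lemma gives $\iint u_*^3 c^{-2} \dxc < \infty$, so $u_*(x, 0+) = 0$.
\end{proof}

\section{Identification of the Limit} \label{sec.id}

We return to the sequence in Theorem \ref{thm.main}. By (\ref{energy}), (\ref{hardy}), Proposition \ref{prop.drag} and Lemma \ref{lem.outer}, the assumptions of Section \ref{sec.comp} hold with $J = \R$ and $u_e = 1$. Pass to a subsequence along which Proposition \ref{prop.comp} holds and $\D \to \D_*$. By (\ref{lsc}) and (\ref{outer}),
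\begin{align} \label{limit.bounds}
\iint u_* (\p_c u_*)^2 \dxc \le \D_*, \qquad \int_{x_0}^{x_0 + 1} \int_0^\infty (1 - u_*)^2 \ud c \ud x \lesssim e^{x_0/8}.
\end{align}

We will use test functions $G$ whose support reaches $c = 0$. The bounds (\ref{tube.bounds}) also hold on $\{ x \in I, \ \psi < K \}$, so $\iint \omega \dxc \le \| \omega \| \| u \|$ is bounded there. Consequently, if $G$ has bounded support and $|G_{xc}| \lesssim c^{-1/2}$ with $G(x,0) = 0$, then
\begin{align} \label{flux}
\iint \omega G_x \dxc \to \iint \omega_* G_x \dxc = \frac12 \iint (1 - u_*^2) G_{xc} \dxc.
\end{align}

\subsection{The Momentum Deficit}

Define $M(x) := \int_0^\infty (1 - u_*) \ud c$. For $\xi \in C_c^\infty(\R \times [0,\infty))$, define
\begin{align*}
\sigma(\xi) := \iint \big( (u_* - 1) \xi_x - \omega_* \xi_c \big) \dxc.
\end{align*}

\begin{lemma} \label{lem.deficit}
The functional $\sigma$ is a nonnegative measure, and its $x$-marginal is $M'$. In particular $M$ is nondecreasing. Moreover $M \le \D_*$.
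\end{lemma}

\begin{proof}
\textit{Step 1: Energy deficit.} Let $\chi \in C_c^\infty(\R)$ with $0 \le \chi \le 1$. Use (\ref{tube}) with
\begin{align*}
G = \chi(x) \, n (1 - e^{-c/n}) \, \zeta(c/K), \qquad K \ge 1.
\end{align*}
Here $G_c \le 1$ and $G_{cc} \le C n K^{-2} \mathbf{1}_{\{K < c < 2K\}}$. Since $\omega \ge 0$, it follows from (\ref{lapG}), (\ref{energy}) and (\ref{H1}) that the left side of (\ref{tube}) is at most $\D + C_{n,\chi} / K + o(1)$. Letting $\eps \to 0$ and then $K \to \infty$, we get
\begin{align*}
- \int \chi' E_n \ud x \le \D_*, \qquad E_n(x) := \frac12 \int_0^\infty (1 - u_*^2) e^{-c/n} \ud c.
\end{align*}
Let $\chi$ rise from $0$ to $1$ on $(x_0, x_0 + 1)$ and fall back to $0$ near a given Lebesgue point of $E_n$. By (\ref{limit.bounds}), $\int_{x_0}^{x_0 + 1} E_n \to 0$ as $x_0 \to -\infty$. Hence $E_n \le \D_*$ a.e. Letting $n \to \infty$,
\begin{align} \label{Ebound}
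E(x) := \frac12 \int_0^\infty (1 - u_*^2) \ud c \le \D_*, \qquad M \le 2 E \le 2 \D_*.
\end{align}

\textit{Step 2: Monotonicity.} Let $w := (u_*^2 + \delta^2)^{1/2}$. Dividing (\ref{Pr}) by $w$ gives
\begin{align*}
\p_x w = \p_c \Big( \frac{u_* \omega_*}{w} \Big) - \frac{\delta^2 u_* (\p_c u_*)^2}{w^3}.
\end{align*}
This chain rule is justified by mollifying $u_*^2$, because $u_*^2$ and $\p_c u_*^2$ are locally bounded and $u_* (\p_c u_*)^2 \in L^1$. Letting $\delta \to 0$ gives $\p_x u_* \le \p_c \omega_*$. Thus $\sigma(\xi) \ge 0$ for all $\xi \ge 0$ that vanish near $c = 0$.

For a general $\xi \ge 0$, apply this to $\xi h_\delta(c)$. The additional term $- \iint \omega_* \xi h_\delta'$ is nonpositive, so again $\sigma(\xi) \ge 0$. Taking $\xi = \chi(x) \zeta(c/K)$ and letting $K \to \infty$ gives $\int \chi \ud \sigma = - \int \chi' M \ud x$.

\textit{Step 3: The far wake.} Let $g := 1 - u_*^{3/2}$. By (\ref{Ebound}), $\| g(x, \cdot) \|$ is bounded. By (\ref{limit.bounds}), $\| g_c(x_j, \cdot) \| \to 0$ along some sequence $x_j \to \infty$. Hence $\sup_c (1 - u_*(x_j, c)) \to 0$, and
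\begin{align*}
M(x_j) - E(x_j) = \frac12 \int_0^\infty (1 - u_*(x_j,c))^2 \ud c \to 0.
\end{align*}
Since $M$ is nondecreasing and $E \le \D_*$, we conclude that $M \le \D_*$.
\end{proof}

\subsection{Comparison with Blasius}

On $0 < x < L$ set
\begin{align*}
r := \frac{u_*}{\bar{u}}, \qquad r_0 := \sqrt{\tau / \bar{\tau}}, \qquad \Pi(t) := 2t^3 - 3t^2 + 1 = (t - 1)^2 (2t + 1).
\end{align*}
Note that $\Pi(t) \ge |t - 1|^3$ for $t \ge 0$. Define also
\begin{align*}
\mathcal{M}(x) := \int_0^\infty \frac{1 - u_*^2 - (1 - \bar{u})^2}{2 \bar{u}} \ud c = M(x) - \int_0^\infty \frac{(u_* - \bar{u})^2}{2 \bar{u}} \ud c.
\end{align*}
The first expression, together with $u_* \le 1$ and self-similarity, gives a lower bound. The second, together with Lemma \ref{lem.deficit}, gives an upper bound:
\begin{align} \label{Mbounds}
- C \sqrt{x} \le \mathcal{M}(x) \le \D_*.
\end{align}

\begin{lemma} \label{lem.rel}
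For $\chi \in C_c^\infty(0,L)$ with $0 \le \chi \le 1$,
\begin{align} \label{rel}
\limsup_{\eps \to 0} \int \chi \Big( \tau + \frac{\bar{\tau}}{3} \Pi(r_0) \Big) \ud x + \frac16 \iint \chi |\bar{u}_x| \Pi(r) \dxc \le - \int \chi' \mathcal{M} \ud x.
\end{align}
\end{lemma}

\begin{proof}
On the plate, the Blasius profile satisfies
\begin{align} \label{blas}
\bar{u}_x = (\bar{u} \bar{u}_c)_c < 0, \qquad \int_0^\infty |\bar{u}_x| \ud c = \bar{\tau}.
\end{align}
Pass to a subsequence that attains the $\limsup$ in (\ref{rel}), and along which the integral of $\chi \ee$ over $\{ 2^j < \psi < 2^{j+1} \}$ converges for every $j \ge 0$. By (\ref{hardy}), these limits are summable in $j$.

Apply Lemma \ref{lem.wall} with $b = \bar{u}$ and $K = 2^j$. Let $\eps \to 0$, using Fatou's lemma and (\ref{flux}). Then let $j \to \infty$, using $|G_{xc}| \lesssim 1 / \bar{u}$, (\ref{Ebound}) and dominated convergence. The result is
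\begin{align} \label{rel1}
\limsup_{\eps \to 0} \frac23 \int \chi \bar{\tau} r_0^3 \ud x + \frac13 \iint \chi |\bar{u}_x| r^3 \dxc \le - \frac12 \iint (1 - u_*^2) \, \p_x \Big( \frac{\chi}{\bar{u}} \Big) \dxc.
\end{align}
Next, observe that
\begin{align*}
\frac{1 - u_*^2}{2 \bar{u}^2} \, \bar{u}_x = - \p_x \frac{(1 - \bar{u})^2}{2 \bar{u}} + \frac{r^2 - 1}{2} |\bar{u}_x|.
\end{align*}
The right side of (\ref{rel1}) therefore equals
\begin{align*}
- \int \chi' \mathcal{M} \ud x + \frac12 \iint \chi |\bar{u}_x| (r^2 - 1) \dxc.
\end{align*}
Now (\ref{rel}) follows from (\ref{blas}) and the two identities
\begin{align*}
\tfrac13 r^3 - \tfrac12 (r^2 - 1) = \tfrac16 \Pi(r) + \tfrac13, \qquad \tfrac23 r_0^3 + \tfrac13 = r_0^2 + \tfrac13 \Pi(r_0).
\end{align*}
\end{proof}

\subsection{Proof of the Main Theorem}

\begin{proof}[Proof of Theorem \ref{thm.main}]
In (\ref{rel}), let $\chi$ increase from $0$ to $1$ inside $(0,\eta)$ and decrease back to $0$ inside $(L - \eta, L)$. By (\ref{Mbounds}), the right side is at most $\D_* + C \sqrt{\eta}$. By (\ref{edge}), $\liminf \int \chi \tau \ge \D_* - C \eta^{1/6}$. The drag cancels, and we are left with
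\begin{align*}
\limsup_{\eps \to 0} \int_\eta^{L - \eta} \bar{\tau} |r_0 - 1|^3 \ud x + \int_\eta^{L - \eta} \int_0^\infty |\bar{u}_x| \, |r - 1|^3 \ud c \ud x \lesssim \eta^{1/6}.
\end{align*}
The left side does not decrease as $\eta \downarrow 0$, so it vanishes for every $\eta$. Hence $u_* = \bar{u}$ for $0 < x < L$, and $\tau \to \bar{\tau}$ in $L^{3/2}_{loc}(0,L)$. By (\ref{edge}), $\tau \to \bar{\tau}$ in $L^1(0,L)$. In particular $\D_* = 2 f''(0) \sqrt{L}$, which gives (\ref{main.drag}).

By (\ref{blas}) and self-similarity, $M(x) = 2 f''(0) \sqrt{x}$ on $(0,L)$. Since $M$ is nondecreasing and $0 \le M \le \D_*$, we must have $M = 0$ for $x < 0$ and $M = \D_*$ for $x > L$. The first fact says that $u_* = 1$ upstream of the plate. The second says that $\sigma$ vanishes on $\{ x \ge L \}$, that is,
\begin{align*}
\iint_{x > L} \big( (u_* - 1) \xi_x - u_* \p_c u_* \, \xi_c \big) \dxc + \int_0^\infty (\bar{u}(L,c) - 1) \xi(L,c) \ud c = 0
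\end{align*}
for all $\xi \in C_c^\infty(\R \times [0,\infty))$. This is the weak form of (\ref{wake}).

This problem has at most one solution with $0 \le u_* \le 1$, $1 - u_* \in L^\infty_x L^2_c$ and $\p_c u_*^2 \in L^2$. Indeed, given two such solutions $u_1$, $u_2$, test the difference of the equations against $\int_x^X (u_1^2 - u_2^2) \ud x'$ on $L < x < X$. This is Oleinik's classical argument (see \cite[Chapter 5]{Vazquez}), and it gives $\iint (u_1 - u_2)(u_1^2 - u_2^2) \le 0$. Hence $u_* = \bar{u}$ on all of $\R \times (0,\infty)$.

The limits do not depend on the subsequence, so (\ref{main.drag}) and (\ref{main.profile}) hold for the whole sequence. Finally, (\ref{poinc}) gives $\int_0^1 |\nabla \phi|^2 \ud Y \lesssim F + \sqrt{F}$. Lemma \ref{lem.outer} then shows that $\U \to (1,0)$ in $L^2_{loc}(\overline{\Omega})$.
\end{proof}

\appendix

\part*{Appendix}

\section{Existence of Solutions} \label{app}

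For completeness we record the classical Leray--Hopf argument in the present geometry. It gives no information on the sign of $U$.

\begin{proposition}
For all $\eps, L > 0$, problem (\ref{NS})--(\ref{BC}) has a solution in the sense of Definition \ref{def.sol}.
\end{proposition}

\begin{proof}
Let $\chi \in C_c^\infty(\R)$ equal $1$ on $[0,L]$. For $d < \frac12$ let $\phi_0 := - \chi(x) Y \zeta(Y/d)$, so that $\| \nabla \phi_0 \|_{L^4} \lesssim d^{1/4}$. We seek $\phi = \phi_0 + \Theta$ with $\Theta \in \HH_0$. For the corresponding velocity,
\begin{align*}
\U \cdot \nabla \Theta = \Theta_x + \phi_{0Y} \Theta_x - \phi_{0x} \Theta_Y.
\end{align*}
By (\ref{null}) and the bound $\| \nabla \Theta \|_{L^4} \lesssim \| \Delta \Theta \|$,
\begin{align*}
\B(\Theta) \ge (\eps - C d^{1/4}) \| \Delta \Theta \|^2 - C_{d,\eps} \| \Delta \Theta \|.
\end{align*}
Fix $d$ with $C d^{1/4} \le \eps / 2$, and take a Galerkin basis of $\HH_0$ whose elements have bounded support. Brouwer's theorem gives Galerkin solutions that are bounded in $\HH$. Their gradients are compact in $L^4_{loc}(\overline{\Omega})$, so any weak limit is a solution.
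\end{proof}

\end{document}
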